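# Exact Optimal Transport Is Subquadratic Whenever Closest Pair Is

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Transportation problem: given $n$ sources, $n$ sinks and a cost for every source–sink pair, ship the supplies to the sinks at minimum total cost. In most applications the costs are given implicitly, for instance as distances between points, yet exact algorithms for general costs read all $n^2$ of them. It is known that the Closest Pair problem reduces to Transportation (Rohatgi, APPROX 2019). A converse was known for $(1+\varepsilon)$-approximation (Beretta et al., FOCS 2025).

We prove an exact converse, for arbitrary polynomially bounded integer costs and masses. If the additively weighted closest pair can be found in time $n^{2-\delta}$, then an optimal transportation plan can be found in randomized time $n^{2-\delta^2/36+o(1)}$. It follows that exact 2-Wasserstein transport and Euclidean Closest Pair are subquadratic-equivalent, up to two dimensions, and that exact 2-Wasserstein transport is truly subquadratic in every fixed dimension. The same algorithm shows that solving $n$ instances with a common cost matrix is subcubic-equivalent to All-Pairs Shortest Paths.

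## 1 Introduction

An instance of the Transportation problem consists of two $n$-element sets $A$ and $B$, a cost $c_{uv}\ge0$ for every *edge* $(u,v)\in A\times B$, supplies $a_u\ge0$ and demands $b_v\ge0$ with equal sums. A *plan* is a vector $f\ge0$ with $\sum_vf_{uv}=a_u$ and $\sum_uf_{uv}=b_v$. The goal is to find a plan that minimizes $\sum c_{uv}f_{uv}$, and we denote this minimum by $\mathsf{OPT}$. Throughout, all data are integers, and the costs and the total supply are at most $W=n^{O(1)}$. Special cases include the assignment problem and the computation of Wasserstein distances.

Minimum-cost flow algorithms solve the problem in time $n^{2+o(1)}$ [CKL+22, BCP+23], which is almost optimal if the cost matrix must be read. When the costs come from a rule, such as $c_{uv}=\|u-v\|^2$, the input is much smaller than the matrix. There is still an obstacle: verifying a dual solution means finding the edge of minimum reduced cost, which is a closest-pair problem with additive weights. This suggests the following question.

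> **Q1:** Does a truly subquadratic algorithm for closest pair imply one for exact Transportation?

We show that it does, with no assumption on the structure of the costs.

### 1.1 Overview of Previous Related Work

**Exact geometric algorithms.** Agarwal, Efrat and Sharir [AES99] solve planar Euclidean matching in time $n^{2+\varepsilon}$. For unit masses, cost scaling takes time roughly $n^{3/2}Q$, where $Q$ is the operation time of a dynamic weighted nearest-neighbor structure [SA12]; see also [Sha13] for integer points in the plane. This bound is subquadratic only if $Q\ll\sqrt n$, which is known for Euclidean costs only in low dimension. Random point sets are studied in [GRS23].

**Reductions.** Rohatgi [Roh19] reduced Closest Pair to the Earth Mover's Distance. Together with [Che18], this rules out, under the Strong Exponential Time Hypothesis, a saving in the exponent that is independent of the dimension. Beretta, Cohen-Addad, Jayaram and Waingarten [BCJW25] reduced the $(1+\varepsilon)$-approximate Earth Mover's Distance to approximate Closest Pair. To our knowledge, no such reduction was known for exact or high-precision solutions.

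**Few passes over the edges.** A natural approach to Q1 is to simulate each pass of a streaming algorithm by closest-pair queries. However, semi-streaming algorithms for exact matching make many passes, for example $n^{2/3+o(1)}$ in [HLMT26]. A small saving per pass cannot pay for them.

### 1.2 Our Results and Techniques

A *closest-pair test of size $m$* receives sets $A'\subseteq A$ and $B'\subseteq B$ of size at most $m$, and $O(\log n)$-bit dyadic numbers $p_u,q_v$. It decides whether some $(u,v)\in A'\times B'$ has $c_{uv}<p_u+q_v$. Fix a constant $0<\delta\le1/2$.

**Theorem 1.1.** *Suppose that a cost can be evaluated in time $n^{o(1)}$, and that closest-pair tests of size $m=n^{\Omega(1)}$ take time $m^{2-\delta+o(1)}$. Then a randomized algorithm computes an optimal plan, with high probability, in time $n^{2-\delta^2/36+o(1)}$.*

In the next corollary, points have polynomially bounded integer coordinates, and their dimension is $d=n^{o(1)}$. Closest Pair is the ordinary bichromatic Euclidean problem, without weights.

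**Corollary 1.2.**

1. *If Closest Pair on $m=n^{\Omega(1)}$ points in dimension $d+2$ takes time $m^{2-\delta+o(1)}$, then Transportation with costs $\|u-v\|^2$ in dimension $d$ can be solved exactly in time $n^{2-\delta^2/36+o(1)}$.*
2. *If the same holds in dimension $d+3$, then Transportation with costs $\|u-v\|$ can be solved within the same time to additive error $n^{-C}$, for any constant $C$.*
3. *Conversely, Closest Pair in dimension $d$ reduces to one Transportation instance with costs $\|u-v\|^2$ in dimension $d+2$.*

Closest Pair is truly subquadratic in every fixed dimension [AESW91], so parts 1 and 2 are unconditional there.

**Corollary 1.3.** *The problem of solving $n$ Transportation instances that share an $n\times n$ cost matrix has a truly subcubic randomized algorithm if and only if All-Pairs Shortest Paths with polynomially bounded integer weights has one.*

For squared distances in fixed dimension, a short separate argument gives a better exponent.

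**Theorem 1.4.** *For fixed $d$ and $\zeta>0$, Transportation with costs $\|u-v\|^2$ in dimension $d$ can be solved exactly in expected time $O(n^{2-2/(d+2)+\zeta})$.*

We do not obtain strongly polynomial bounds, and for unsquared distances we obtain high precision rather than exact optimality.

**Pinning vertices.** Our starting point is the minimum vertex-cut algorithm of Chuzhoy and Trabelsi [CT25], which computes an exact flow in a dense graph in less time than it takes to read the graph. They identify a set in which few vertices lie on the wrong side of the optimal cut. Any vertex with many neighbors in this set is then pinned down, and its remaining edges can be ignored. The other vertices have few edges into the set, and a subgraph oracle fetches them.

We apply this idea to dual potentials. We construct clusters in which fewer than $\ell$ relevant potentials can move far from the median. A vertex with $\ell$ enforced constraints into its cluster is then pinned as well. All edges that are not protected in this way are fetched by an oracle, which we build from closest-pair tests.

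**Making the clusters stable.** Let $K=n/\ell$. We solve the dual on $n^{2+o(1)}/K$ explicit edges, add the violated edges, and repeat, as in [Cla95, Ass24]. If no edge is violated by more than $V$ times its slack, then averaging $O(V)$ solutions restores feasibility, as in width-based methods [PST95].

A bound of $V\approx K$ would give total time $n^2$ again. To do better, we follow a central path with step size $\eta$. As in interior-point methods [Ren88], this takes about $1/\eta$ steps, but the movement per step is only of order $\eta^2$. The resulting width is $V\approx\eta^2K$, and the total time of the explicit computations is about $\eta n^2$.

This requires a barrier whose weight is spread over vertices rather than edges, in the spirit of [LS14]. The analysis of the clusters uses layered cuts [ET75] and the fact that large degrees force sparse cuts to have large sides [KT19].

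**Organization.** Section 2 contains preliminaries. Section 3 proves Theorem 1.1, deferring its main subroutine to Section 4. Section 5 proves the remaining results.

## 2 Preliminaries

The notation $\tilde O$ hides polylogarithmic factors, and $\hat O$ hides factors $n^{o(1)}$. We write $z_+=\max\{z,0\}$. By adding copies of vertices with zero mass, we assume that $n$ is a sufficiently large power of $2$.

For a potential $x\in\mathbb R^{A\cup B}$, define the *slacks* and the dual objective by
$$s_{uv}(x)=c_{uv}-x_u+x_v,\qquad F(x)=\sum_vb_vx_v-\sum_ua_ux_u .$$
If all slacks are nonnegative, then $F(x)\ge-\mathsf{OPT}$.

### 2.1 Flows and Expanders

**Theorem 2.1** ([CKL+22, BCP+23], with [BNW22] for the potentials). *In an $m$-edge network with integral data bounded by $U$, an integral minimum-cost flow and integral optimal potentials can be computed in time $m^{1+o(1)}\log^{O(1)}U$.*

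Consider minimizing a sum of $m$ terms $\alpha(x_i-x_j+\gamma)_+$, with $\alpha\ge0$, subject to $m$ constraints $x_i-x_j\le\gamma$. This problem is dual to a minimum-cost circulation: a term is an arc of capacity $\alpha$, and a constraint is an uncapacitated arc. For $O(\log n)$-bit dyadic data, Theorem 2.1 therefore gives an exact minimizer with $O(\log n)$-bit dyadic coordinates.

**Theorem 2.2** ([LS21], with uniform demands). *Given an $N$-vertex, $m$-edge undirected graph with edge weights in $[N^{-O(1)},N^{O(1)}]$, and $\phi\in[N^{-O(1)},1]$, one can compute in time $(m+N)^{1+o(1)}$ a partition of the vertices into clusters with the following properties. The edges between clusters have total weight at most $\phi N^{1+o(1)}$. For every cluster $C$ and every $S\subseteq C$ with $|S|\le|C|/2$, the edges between $S$ and $C\setminus S$ have weight at least $\phi|S|$.*

### 2.2 A Listing Oracle

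A *listing query* consists of $A'\subseteq A$, $B'\subseteq B$, a potential $x$ and a threshold $t$. Its answer is
$$\{(u,v)\in A'\times B' : s_{uv}(x)<t\}.$$
The query comes with an upper bound $Y\le n^{2-\Omega(1)}$ on the size of the answer. An oracle has *exponent $\beta$* if it answers in time $\hat O(n^2(Y/n^2)^\beta)$.

**Lemma 2.3.** *Under the hypothesis of Theorem 1.1, there is an oracle with exponent $\delta/3$.*

*Proof.* We use the block technique of [VW18]. Split $A'\times B'$ into blocks of side $m=(n^2/Y)^{1/3}$ and test each block, repeating randomized tests $O(\log n)$ times. This takes time $\hat O(n^2m^{-\delta})$. At most $Y$ blocks are positive, and scanning them takes time $\hat O(Ym^2)=\hat O(n^2/m)$. ∎

### 2.3 Parameters and a Random Sample

Fix $0<\beta\le1/3$. Let $K$ be the largest power of $2$ that is at most $n^{\beta/2}$, and set
$$\ell=n/K,\qquad\eta=K^{-\beta/2},\qquad M=W^2+3.$$
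Let $\theta$ be the largest power of $2$ that is at most $1/(16W)$. Let $\sigma$ be the largest power of $2$ that is at most $\theta^2/(Mn)^2$, and let $\epsilon=\sigma/n^2$. A *grid point* is a point of $[-M,M]^{A\cup B}$ whose coordinates are multiples of a fixed, sufficiently small power of two $\nu=n^{-O(1)}$.

Let $H$ contain every edge independently with probability $1/K$. It can be generated in time $\tilde O(|H|)$. For an edge set $X$, define
$$\mathcal P(X)=\{x\in[-M,M]^{A\cup B}:\ s_e(x)\ge2\theta\ \ \forall e\in H,\quad s_e(x)\ge0\ \ \forall e\in X\},$$
and let $\mathcal P=\mathcal P(A\times B)$. The set of *tight* edges at $x$ is $T(x)=\{e:s_e(x)<\theta\}$.

**Lemma 2.4.** *With high probability, $|H|=O(n\ell)$ and the following hold.*

- **(S1)** *Every grid point $x\in\mathcal P(\emptyset)$ has $|T(x)|=\tilde O(nK)$.*
- **(S2)** *Let $Z$ be the answer to a listing query with a grid point $x$ and a threshold $t\in\theta\mathbb Z\cup\{\infty\}$, possibly restricted to the edges separated by some partition of $A\cup B$. Then $\big|K|Z\cap H|-|Z|\big|\le\xi$, where $\xi=\tilde O(n^{3/2}K^{1/2})\le\ell^2/8$.*

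*Proof.* There are $n^{O(n)}$ grid points and $n^{O(n)}$ sets $Z$. For $x\in\mathcal P(\emptyset)$, the set $T(x)$ is disjoint from $H$. A fixed set of size $CnK\log n$ is disjoint from $H$ with probability at most $e^{-Cn\log n}$, so a union bound gives (S1).

The variable $K|Z\cap H|$ has variance at most $n^2K$, and its summands are at most $K$. Bernstein's inequality and a union bound give (S2). Finally, $\xi\le\ell^2/8$ because $K\le n^{1/6}$. ∎

We assume these properties from now on. They hold for all $x$ and $Z$ simultaneously, so they apply to objects that depend on $H$.

## 3 The Algorithm

Theorem 1.1 follows from Lemma 2.3 and the next theorem.

**Theorem 3.1.** *Given cost evaluation in time $n^{o(1)}$ and a listing oracle with exponent $\beta\le1/3$, an optimal plan can be computed with high probability in time $n^{2-\beta^2/4+o(1)}$.*

### 3.1 The Barrier

A *scale* is a number $\tau=2^i\theta\le W+2M$ with integer $i\ge0$. Let $L=O(\log n)$ be a power of $2$ with $2^L>n$. We define a function for every vertex $w$, scale $\tau$, index $0\le j<L$ and power of two $1\le k\le2n$. Put $r_{\tau,j}=2\tau+(j+\frac12)\tau/L$, and let
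$$\psi_{w,\tau,j,k}(x)=\frac1{4\tau k}\ \max_{\substack{Z\subseteq H_w\\|Z|\le k}}\ \sum_{e\in Z}\big(r_{\tau,j}-s_e(x)\big)_+ ,$$
where $H_w$ is the set of sampled edges incident to $w$.

These functions are convex and nonincreasing in the slacks, and they take values in $[0,1]$ on $\mathcal P(\emptyset)$. Let $\Lambda=\tilde O(n)$ be a power of $2$ that is at least their number. Define
$$\Psi(x)=1+\frac1\Lambda\sum_{w,\tau,j,k}\psi_{w,\tau,j,k}(x),\qquad\Phi_\lambda(x)=\lambda F(x)+\Psi(x)^2 .$$
On $\mathcal P(\emptyset)$ we have $1\le\Psi\le2$, and $\Phi_\lambda$ is convex. Below, $\lambda$ is always a positive $O(\log n)$-bit dyadic number.

**Lemma 3.2.** *Given $X$ and $\lambda$, a grid point that minimizes $\Phi_\lambda$ over $\mathcal P(X)$ to additive error $\epsilon/4$ can be found in time $\hat O(|X|+n\ell)$.*

*Proof.* The sum of the $k$ largest numbers $(g_e)_+$ equals $\min_z\big[kz_++\sum_e(g_e-z)_+\big]$; see [OT03]. Apply this to each function $\psi$, with a new variable $x_{w'}$. Substitute $z=x_w-x_{w'}$ if $w\in A$, and $z=x_{w'}-x_w$ if $w\in B$. Every term now depends on the difference of two variables.

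The box constraints and the terms of $F$ also have this form, relative to a variable fixed at $0$. Hence, by Section 2.1, we can compute an exact minimizer $x(\kappa)$ of $\lambda F+2\kappa\Psi$ over $\mathcal P(X)$ for any dyadic $\kappa\in[1,2]$, within the stated time.

Let $\zeta$ be a small multiple of $\epsilon$ that is a power of $2$. Binary search finds $\kappa_1$ and $\kappa_2=\kappa_1+\zeta$ with $\Psi(x(\kappa_1))\ge\kappa_1$ and $\Psi(x(\kappa_2))\le\kappa_2$. Choose a dyadic convex combination $\bar x$ of these two points for which the corresponding combination $\bar\Psi$ of their $\Psi$-values is within $2\zeta$ of $\kappa_1$. Both points minimize $\lambda F+2\kappa_1\Psi$ to error $2\zeta$. Therefore
$$\Phi_\lambda(\bar x)\le\lambda F(\bar x)+\bar\Psi^2\le\min_{\mathcal P(X)}\big(\lambda F+2\kappa_1\Psi-\kappa_1^2\big)+O(\zeta)\le\min_{\mathcal P(X)}\Phi_\lambda+O(\zeta).\qquad∎$$

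### 3.2 A Stability Inequality

For two points $\hat x$ and $x$, write $x_\sigma=\hat x+\sigma(x-\hat x)$. For a convex function $g$, define
$$J_g(\hat x,x)=g(x)-g(\hat x)-\frac{g(x_\sigma)-g(\hat x)}\sigma\ \ge0 .$$
This is a finite-difference version of the Bregman divergence, and it is linear in $g$.

We call $\hat x\in\mathcal P(X)$ *$(X,\lambda)$-stationary* if $\Phi_\lambda(x_\sigma)\ge\Phi_\lambda(\hat x)-\epsilon$ for all $x\in\mathcal P(X)$. The output of Lemma 3.2 is $(X,\lambda)$-stationary.

We call a grid point *$\lambda$-central* if it lies in $\mathcal P$ and minimizes $\Phi_\lambda$ over $\mathcal P$ to error $\epsilon$.

**Observation 3.3.** *A $\lambda$-central point $\hat x$ is $(T(\hat x),\lambda)$-stationary.*

*Proof.* Let $x\in\mathcal P(T(\hat x))$. Between $\hat x$ and $x_\sigma$, every slack changes by at most $4M\sigma<\theta$. So the edges that are not tight keep nonnegative slack, and $x_\sigma\in\mathcal P$. ∎

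**Lemma 3.4.** *Let $\hat x$ be $(X,\lambda)$-stationary, and let $\lambda\le\lambda'\le(1+\eta)\lambda$. Then every $x\in\mathcal P(X)$ satisfies*
$$\Phi_{\lambda'}(x)-\Phi_{\lambda'}(\hat x)\ \ge\ 2J_\Psi(\hat x,x)-5\eta^2 .$$

*Proof.* Put $h=\Psi(\hat x)$, $\Delta=\Psi(x)-h$, $g=\lambda(F(x)-F(\hat x))$ and $J=J_\Psi(\hat x,x)$. Then $\Psi(x_\sigma)-h=\sigma(\Delta-J)$, and this quantity has absolute value at most $M\sigma/\theta$. Dividing the stationarity condition by $\sigma$ gives
$$g+2h(\Delta-J)\ge-\epsilon/\sigma-\sigma M^2/\theta^2\ge-2/n^2 .$$
Write $\lambda'=(1+\eta')\lambda$. The left-hand side of the lemma equals
$$(1+\eta')g+2h\Delta+\Delta^2\ \ge\ 2(1+\eta')hJ-2\eta'h\Delta+\Delta^2-4/n^2\ \ge\ 2J-\eta^2h^2-4/n^2 .$$
The claim follows because $h\le2$ and $4/n^2\le\eta^2$. ∎

### 3.3 The Main Technical Subroutine

The next lemma shows that a small set of constraints limits the violation of all the others, at every point with small divergence.

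**Lemma 3.5.** *There is a power of two $V=\tilde O(\eta^2K)$ with the following property. Given a grid point $\hat x\in\mathcal P(\emptyset)$, one can compute, with high probability, a set $G(\hat x)$ of $\hat O(n\ell)$ edges such that every $x\in\mathcal P(G(\hat x))$ with $J_\Psi(\hat x,x)\le6\eta^2$ satisfies*
$$s_e(x)\ge-V\,s_e(\hat x)\qquad\text{for all }e\notin T(\hat x).$$
*The algorithm takes time $\hat O(n\ell)$ and makes $\tilde O(1)$ listing queries, each with $Y=\hat O(n\ell)$.*

We prove the lemma in Section 4. First we use it to finish the proof of Theorem 3.1.

### 3.4 A Single Phase

A phase receives a $\lambda$-central point $x^0$ and a value $\lambda'\in[\lambda,(1+\eta)\lambda]$. It outputs a $\lambda'$-central point. We write $\Phi=\Phi_{\lambda'}$ and $\Phi^*=\min_{\mathcal P}\Phi$.

Initialize $z=x^0$ and $X=T(x^0)\cup G(x^0)$, and call $x^0$ an *anchor*. Then perform $O(\log n)$ *epochs*. An epoch consists of three steps.

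1. For $j=1,\dots,4V$, compute a *candidate* $x^j$ by applying Lemma 3.2 to $X$ and $\lambda'$. List $T(x^j)$ and add it to $X$.
2. Replace $z$ by $\frac12z+\frac1{8V}\sum_jx^j$.
3. Choose $\Theta(\log n)$ of these candidates independently and uniformly at random, and make them anchors. Add $G(\hat x)$ to $X$ for each new anchor $\hat x$.

Finally, round every coordinate of $z$ down to a multiple of $\nu$, and output the result.

**Claim 3.6.** *If $\hat x$ is an anchor and $x$ is a later candidate of the same phase, then $J_\Psi(\hat x,x)\le6\eta^2$.*

*Proof.* Since $\mathcal P\subseteq\mathcal P(X)$, every candidate $x$ satisfies
$$\Phi(x)\le\Phi^*+\epsilon/4\le\Phi(x^0)+\epsilon/4.\tag{1}$$
Apply Observation 3.3 and Lemma 3.4 to $x^0$. Together with (1), this proves the claim for $\hat x=x^0$. It also shows that every candidate has value at least $\Phi(x^0)-5\eta^2$.

Hence any two candidates differ in value by at most $6\eta^2$. A candidate $\hat x$ is stationary for $\lambda'$ and the set $X$ from which it was computed, and $X$ only grows. Lemma 3.4 now gives $2J_\Psi(\hat x,x)\le11\eta^2$. ∎

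**Claim 3.7.** *With high probability, the following hold at the start of every epoch and after the last one. The point $z$ lies in $\mathcal P$, and every edge $e\notin X$ has an anchor $\hat x$ with $s_e(\hat x)\le4s_e(z)$.*

*Proof.* Both statements hold initially. Consider an epoch, and let $z'$ be the new value of $z$. The box constraints, the constraints of $H$, and the constraints of the edges already in $X$ hold for $z$ and for all candidates. So they hold for $z'$.

Let $e\notin X$ at the start of the epoch, and let $\hat x$ be its anchor. We have $T(\hat x)\cup G(\hat x)\subseteq X$. By Lemma 3.5 and Claim 3.6, every candidate satisfies
$$s_e(x^j)\ge-Vs_e(\hat x)\ge-4Vs_e(z).$$
At most one candidate gives $e$ negative slack, because $e$ then joins $X$. Therefore
$$s_e(z')\ge\tfrac12s_e(z)-\tfrac{4V}{8V}s_e(z)=0,$$
and $z'\in\mathcal P$.

Now suppose that $e\notin X$ after Step 1. Then all the numbers $s_e(x^j)$ are positive, and their mean is at most $2s_e(z')$. At least half of them are thus at most $4s_e(z')$. Step 3 selects one of these candidates with high probability, and we take a union bound over the edges. ∎

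By convexity and (1), every epoch at least halves the amount by which $\Phi(z)$ exceeds $\Phi^*+\epsilon/4$. This amount is initially $n^{O(1)}$. After $O(\log n)$ epochs, $\Phi(z)\le\Phi^*+\epsilon/2$.

Rounding down preserves every constraint of $\mathcal P$, since these are bounds on coordinates or their differences by multiples of $\nu$. It changes $\Phi$ by at most $\epsilon/2$ when $\nu$ is small enough. So the output is $\lambda'$-central.

### 3.5 Completing the Proof of Theorem 3.1

**Initialization.** Set $x_u=-M$ on $A$ and $x_v=M$ on $B$. This point lies in $\mathcal P$ and maximizes all slacks simultaneously, so it minimizes $\Psi$. Since $|F|\le2MW$, it is $\lambda$-central for any $\lambda\le\epsilon/(4MW)$.

Starting from such a $\lambda=n^{-O(1)}$, we run $O(\eta^{-1}\log n)$ phases, each multiplying $\lambda$ by a factor in $[1+\eta/2,1+\eta]$. We stop with a $\lambda$-central point $\hat x$ for some $\lambda\ge8$.

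**Recovering the plan.** Let $X=H\cup T(\hat x)$. Consider any $x\in[-(M-1),M-1]^{A\cup B}$ with nonnegative slack on $X$. Lowering its $A$-coordinates by $2\theta$ gives a point $x'\in\mathcal P(T(\hat x))$ with $F(x')\le F(x)+1/8$. By Observation 3.3, Lemma 3.4 and weak duality,
$$\lambda F(x')+4\ge\Phi_\lambda(x')\ge\Phi_\lambda(\hat x)-5\eta^2\ge-\lambda\,\mathsf{OPT}.$$
Thus $-F(x)\le\mathsf{OPT}+5/8$ for all such $x$.

By linear programming duality, the maximum of $-F(x)$ over these points is the optimum of a relaxed transportation problem. That problem uses only edges of $X$, and it may violate each supply or demand equation at a price of $M-1$ per unit. We compute an integral optimum by Theorem 2.1. Its cost is less than $\mathsf{OPT}+1<M-1$, so it violates no equation. It is therefore a plan, and by integrality its cost is $\mathsf{OPT}$.

**Running time.** In each phase, $X$ receives $\tilde O(1)$ sets $G(\hat x)$ and $\tilde O(V)$ sets $T(x^j)$. By (S1) and $K^3\le n$, we have $|X|=\hat O(n\ell)$. The set $X$ is discarded when the phase ends. The total costs are as follows.

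| Operation | Number of times | Time for each |
|---|---|---|
| Lemma 3.5 | $\tilde O(1/\eta)$ | $\hat O(n^2K^{-\beta})$ |
| Lemma 3.2 | $\tilde O(\eta K)$ | $\hat O(n^2/K)$ |
| Listing tight edges | $\tilde O(\eta K)$ | $\hat O(n^2(K/n)^\beta)$ |

We have $K^{-\beta}=\eta^2$ and $K(K/n)^\beta\le1$. Hence every row totals $\hat O(\eta n^2)=n^{2-\beta^2/4+o(1)}$. ∎

## 4 Main Subroutine: the Proof of Lemma 3.5

Set
$$E=24\Lambda\eta^2,\qquad I=\big\lceil512E/\ell+18\sqrt K\,\big\rceil,$$
and let $V$ be the least power of $2$ that is at least $48I+4$. Since $\eta^2K\ge\sqrt K$, we have $V=\tilde O(\eta^2K)$.

We process every scale $\tau$ separately, and $G(\hat x)$ is the union of all the edges listed. Fix $\tau$, and call an edge *near* if $s_e(\hat x)<2\tau$. We show that every point $x$ as in the lemma satisfies
$$s_e(x)\ge-V\tau\qquad\text{whenever }\tau\le s_e(\hat x)<2\tau.\tag{2}$$
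Every edge outside $T(\hat x)$ belongs to such a range for some scale, so this suffices.

### 4.1 Step 1: Weights

For a vertex $w$ and $0\le j\le L$, let
$$N_j(w)=\{e\in H_w:s_e(\hat x)<2\tau+j\tau/L\}.$$
If $N_0(w)$ is empty, set $k(w)=0$. Otherwise, since $2^L>n$, some $j<L$ has $|N_{j+1}(w)|\le2|N_j(w)|$. Fix such a $j$, put $N(w)=N_j(w)$, and let $k(w)$ be the least power of $2$ that is at least $|N_{j+1}(w)|$. Then $N(w)$ contains all sampled near edges at $w$, and
$$k(w)/4<|N(w)|\le k(w).$$

**Claim 4.1.** *Let $x\in\mathcal P(\emptyset)$ satisfy $J_\Psi(\hat x,x)\le6\eta^2$, and let $y=x-\hat x$. Then*
$$\sum_{w:\,k(w)>0}\ \frac1{k(w)}\sum_{(u,v)\in N(w)}\big(|y_u-y_v|-3\tau\big)_+\ \le\ E\tau.\tag{3}$$

*Proof.* Fix $w$ and its index $j$. Write $k=k(w)$, $r=r_{\tau,j}$, $\psi=\psi_{w,\tau,j,k}$ and $g_e=(r-s_e)_+$. Between $\hat x$ and $x_\sigma$, slacks change by less than $\tau/(2L)$. So $g_e$ vanishes at both points for every $e\in H_w\setminus N_{j+1}(w)$.

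Since $|N_{j+1}(w)|\le k$, the function $4\tau k\psi$ equals $\sum_{e\in N_{j+1}(w)}g_e$ at these two points. At $x$ it is at least this sum. Therefore
$$4\tau k\,J_\psi\ \ge\sum_{e\in N_{j+1}(w)}J_{g_e}\ \ge\sum_{e\in N(w)}J_{g_e}.$$

For $e=(u,v)\in N(w)$, the function $g_e$ is linear between $\hat x$ and $x_\sigma$, and so $J_{g_e}=(s_e(x)-r)_+$. We also have $0\le s_e(\hat x)<3\tau$, $s_e(x)\ge0$, $r\le3\tau$ and $s_e(x)-s_e(\hat x)=y_v-y_u$. These imply $J_{g_e}\ge(|y_u-y_v|-3\tau)_+$.

Sum over $w$. All other functions $\psi$ have nonnegative divergence, so the left-hand side of (3) is at most $4\tau\Lambda J_\Psi\le E\tau$. ∎

### 4.2 Step 2: Clusters and Listed Edges

**Light vertices.** Call $w$ *light* if $Kk(w)<128\ell$. The light vertices are incident to $O(n\ell/K)$ sampled near edges. By (S2), they are incident to $O(n\ell)$ near edges in all. We list these edges with two queries.

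We partition the other near edges into $O(\log^2n)$ *groups*, according to the pair $(k(u),k(v))$. Fix a group, and put
$$k=\min\{k(u),k(v)\},\qquad D=Kk\ge128\ell,\qquad U=\{w:k(w)\ge k\}.$$

**Clusters.** Define a weighted graph $\Gamma$ on $A\cup B$, in which every $w\in U$ adds weight $1/k(w)$ to every edge of $N(w)$. It has three properties.

- Every edge has weight at most $2/k$.
- Every sampled edge of the group has weight at least $1/k$.
- Every vertex of $U$ has weighted degree more than $1/4$.

Apply Theorem 2.2 to $\Gamma$ with $\phi=\ell/D$. Call $w\in U$ *attached* if its edges inside its cluster have weight at least $1/8$. An edge of the group is a *core edge* if its endpoints are attached and lie in the same cluster.

**Listing the other edges of the group.** At an unattached vertex of $U$, the edges that leave the cluster outweigh those that stay. So the edges that join different clusters or touch such a vertex have total weight $\hat O(\phi n)$.

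Consequently, $\hat O(k\phi n)=\hat O(n\ell/K)$ sampled edges of the group are not core edges. By (S2), the group has $\hat O(n\ell)$ non-core edges in all.

We list them as follows. Two queries find the edges with an unattached endpoint. For the edges between clusters, number the clusters. For each bit position and each bit value, query the vertices of $A$ whose cluster number has this bit against the vertices of $B$ whose cluster number has the opposite bit. All queries are restricted to the vertices of the group.

**Listing some core edges.** For every vertex, we list at least $\ell$ of its core edges, or all of them if it has fewer.

Consider the attached vertices of the group in $A$; the side $B$ is symmetric. Order the attached vertices of the group in $B$ at random. Query the prefixes of lengths $\ell,2\ell,4\ell,\dots$, ending with the whole set. Each query uses only those vertices of $A$ for which fewer than $\ell$ core edges have been found.

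By the Chernoff bound for sampling without replacement, with high probability a vertex with fewer than $\ell$ core edges in one prefix has at most $4\ell$ in the next. So every query returns $O(n\ell)$ core edges, together with at most $\hat O(n\ell)$ other edges.

The size and time bounds of Lemma 3.5 follow. It remains to prove (2).

### 4.3 Step 3: Pinning the Vertices

Let $x$ be as in Lemma 3.5, and let $y=x-\hat x$. Fix a group and one of its clusters $C$. Let $o$ be a median of $y$ on $C$, and put $R=12I\tau$. The *length* of an edge $(u,v)$ is $|y_u-y_v|$. By (3), the $\Gamma$-weighted sum of $(\text{length}-3\tau)_+$ over all edges is at most $E\tau$.

**Claim 4.2.** *Fewer than $\ell$ attached vertices of $C$ have $y_w>o+2R$, and fewer than $\ell$ have $y_w<o-2R$.*

*Proof.* We prove the first statement; the second is symmetric. For $\rho\ge0$, let $S_\rho=\{w\in C:y_w>o+\rho\}$, so that $|S_\rho|\le|C|/2$. Suppose that $S\subseteq S_{2R}$ consists of exactly $\ell$ attached vertices.

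*The set $S_R$ is large.* The edges between $S$ and $C\setminus S_R$ have length more than $R$. Their weight is therefore at most $E\tau/(R-3\tau)\le\ell/32$.

The weighted degrees of the vertices of $S$ inside $C$ sum to at least $\ell/8$, and an edge is counted at most twice. So the edges with one endpoint in $S$ and the other in $S_R$ have weight at least $\ell/32$. There are thus at least $k\ell/64$ such sampled edges.

These edges lie in two rectangles with at most $\ell|S_R|$ pairs in total. By (S2), $D\ell/64\le\ell|S_R|+2\xi$. Hence
$$|S_R|\ge D/128\ge\ell.\tag{4}$$

*The level sets grow too quickly.* For $0\le i\le I$, let $n_i=|S_{12i\tau}|$. For $i\ge1$, the $i$th *layer* is $S_{12(i-1)\tau}\setminus S_{12i\tau}$, and it has $m_i=n_{i-1}-n_i$ vertices. The $i$th *cut* separates $Q_i=S_{(12i-6)\tau}$ from the rest of $C$. Let $g_i$ be the weight of the edges of this cut that do not lie inside the $i$th layer.

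An edge counted by some $g_i$ has length $t>6\tau$. It crosses at most $1+t/(12\tau)\le(t-3\tau)/(2\tau)$ of the cuts. Therefore $\sum_ig_i\le E/2$, and more than $I/2$ indices have $g_i\le E/I\le\ell/512$.

Fix such an index. By (S2), the $i$th layer contains at most $(m_i^2+\xi)/K$ sampled edges. The expansion of $C$ gives
$$\frac\ell D|Q_i|\le g_i+\frac2k\cdot\frac{m_i^2+\xi}K,\qquad\text{that is,}\qquad\ell|Q_i|\le Dg_i+2m_i^2+2\xi .$$
By (4), each of $Dg_i$ and $2\xi$ is at most $\ell|Q_i|/4$. It follows that $m_i\ge\frac12\sqrt{\ell|Q_i|}\ge\frac12\sqrt{\ell n_i}$.

If $n_{i-1}\le4n_i$, then
$$\sqrt{n_{i-1}}-\sqrt{n_i}=\frac{m_i}{\sqrt{n_{i-1}}+\sqrt{n_i}}\ge\frac{\sqrt\ell}6 .$$
Otherwise, this difference is at least $\sqrt{n_i}\ge\sqrt\ell$, by (4).

All the differences $\sqrt{n_{i-1}}-\sqrt{n_i}$ are nonnegative, and they sum to at most $\sqrt{2n}$. So there are at most $6\sqrt{2K}<9\sqrt K\le I/2$ such indices, a contradiction. ∎

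We can now prove (2). Let $e=(u,v)$ satisfy $\tau\le s_e(\hat x)<2\tau$. If $e$ is listed, then $s_e(x)\ge0$. Otherwise, $e$ is a core edge in some cluster $C$, and each of its endpoints has at least $\ell$ listed core edges in the same group.

By Claim 4.2, some listed core edge $(u,v')$ has $y_{v'}\le o+2R$. This edge is near and has nonnegative slack at $x$. Hence
$$y_u\le y_{v'}+s_{uv'}(\hat x)\le o+2R+2\tau .$$
Symmetrically, $y_v\ge o-2R-2\tau$. Therefore
$$s_e(x)=s_e(\hat x)+y_v-y_u\ge-(48I+4)\tau\ge-V\tau .$$
This completes the proofs of Lemma 3.5, Theorem 3.1 and Theorem 1.1. ∎

## 5 Applications

### 5.1 Point Sets: Proof of Corollary 1.2

**Part 1.** We implement the test $\|u-v\|^2<p_u+q_v$. After scaling, the weights are integers. Let $P$ be the largest weight. Append the coordinates $(\sqrt{P-p_u},0)$ to $u$ and $(0,\sqrt{P-q_v})$ to $v$. The new squared distance is the integer $\|u-v\|^2-p_u-q_v+2P$.

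Round the new coordinates to $O(\log n)$ bits, so that squared distances change by less than $1/2$, and rescale to integers. One Closest Pair computation now decides the test, and Theorem 1.1 applies.

**Part 2.** Use the costs $c_{uv}=\lfloor Q\|u-v\|\rfloor$, for an integer $Q=n^{O(1)}$ with $Q\ge Wn^C$, where $W$ bounds the total supply.

First observe that a test can be restricted to the pairs satisfying an order condition $\alpha_u<\alpha'_v$. Sort the points by these keys, placing $B$ before $A$ among ties, and split at the median. Test the points of $A$ in the lower half against the points of $B$ in the upper half. Then recurse on both halves, using brute force below size $\sqrt m$. Since $\delta\le1/2$, the time remains $m^{2-\delta+o(1)}$, and only instances of size $n^{\Omega(1)}$ arise.

Write $\{\cdot\}$ for the fractional part. We have $c_{uv}<p_u+q_v$ if and only if, for some $i\in\{0,1,2\}$,
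$$\{p_u\}+\{q_v\}>i-1\qquad\text{and}\qquad Q\|u-v\|<p'_u+q'_v,$$
where $p'_u=\lfloor p_u\rfloor+i$ and $q'_v=\lfloor q_v\rfloor$. The first inequality is an order condition. The second holds if and only if the order condition $p'_u+q'_v>0$ holds and
$$Q^2\|u-v\|^2+(p'_u-q'_v)^2<2(p'_u)^2+2(q'_v)^2 .$$
This is a test as in Part 1, in dimension $d+1$.

**Part 3.** Map $u$ to $\tilde u=(u,\|u\|^2,1)$ and $v$ to $\tilde v=(-2v,1,\|v\|^2)$, so that $\langle\tilde u,\tilde v\rangle=\|u-v\|^2$. Give each of these points mass $1$. On each side, add the zero vector with mass $n-1$.

Under inner-product costs, every plan ships at least one unit between original points, and a plan can ship exactly one unit between any chosen pair. All costs are nonnegative, so the optimum is the smallest squared distance. Finally, $\|\tilde u-(-\tilde v)\|^2=2\langle\tilde u,\tilde v\rangle+\|\tilde u\|^2+\|\tilde v\|^2$, and the last two terms contribute the same amount to every plan. ∎

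### 5.2 A Shared Cost Matrix: Proof of Corollary 1.3

All-Pairs Shortest Paths is subcubic-equivalent to detecting a triangle of negative weight [VW18]. Suppose that detection on $m$ vertices takes time $O(m^{3-\delta})$.

We run the algorithm of Theorem 3.1 on all $n$ instances in lockstep. Padding with empty queries ensures that they use the same sequence of bounds $Y$. Following [CT25], we answer their queries in bulk by listing triangles.

Form a tripartite graph on the instances, $A$ and $B$. If instance $i$ asks about $x^i$ and $t^i$, give its edges to $u$ and $v$ the weights $-x^i_u-t^i$ and $x^i_v$, respectively. Omit these edges for vertices outside the query. Give $(u,v)$ the weight $c_{uv}$, and scale all weights to integers. The negative triangles are exactly the answers, and there are at most $nY$ of them.

Split each part into blocks of size $m=(n^2/Y)^{1/4}$, test all triples of blocks, and scan the positive triples. This takes time $\tilde O(n^3m^{-\delta}+nYm^3)$, which amounts to an oracle with exponent $\delta/4$ for each instance. The total time is $n^{3-\delta^2/64+o(1)}$.

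For the converse, take a complete tripartite graph with weights $\omega$ and $n$-element parts $\mathcal I,A,B$. Add a source $a^i$ and a sink $b^i$ for every $i\in\mathcal I$. Set
$$c_{uv}=\omega(u,v),\qquad c_{a^iv}=-\omega(i,v),\qquad c_{ub^i}=-\omega(i,u),$$
and make all costs $c_{a^ib^j}$ prohibitively large. A common shift makes the costs nonnegative.

Instance $i$ puts mass $1$ on every vertex of $A\cup B$, and mass $n-1$ on $a^i$ and $b^i$. An integral optimal plan uses exactly one edge of $A\times B$. Up to a known constant, its cost is the minimum weight of a triangle through $i$. ∎

### 5.3 Fixed Dimension: Proof of Theorem 1.4

We use a standard consequence of simplex range searching [CSW92, Mat93]. For $n$ points and $n$ halfspaces in $\mathbb R^{d+1}$, the point–halfspace containment graph can be written as a union of bicliques with $O(n^{2-2/(d+2)+\zeta})$ vertices in total, within the same expected time. Compressing flow networks by bicliques is due to [FM95], and it was applied to geometric matching in [CCCK24]. We combine it with a scaling of the reduced costs.

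Maintain an integral potential $x$ with nonnegative slacks, starting from $x=0$. Let $g=\mathsf{OPT}+F(x)$, which is the optimum under the costs $s(x)$. Let $\tilde s_e$ be $s_e(x)$ rounded down to a power of $2$, or $0$ if $s_e(x)=0$.

For each $t\in\{0,1,2,4,\dots\}$ up to the largest slack, the condition $s_{uv}(x)<\max\{1,2t\}$ says that the point $(u,\|u\|^2-x_u)$ lies in a halfspace determined by $v$. Cover these pairs by bicliques. Replace each biclique by a new vertex, with incoming arcs of cost $t$ and outgoing arcs of cost $0$. In the resulting uncapacitated network, the distance from $u$ to $v$ is $\tilde s_{uv}$.

Theorem 2.1 gives an optimal flow and integral potentials $y$ with $y_u-y_v\le\tilde s_{uv}\le s_{uv}(x)$. Since $\tilde s\ge s(x)/2$, we have $-F(y)\ge g/2$. Replacing $x$ by $x+y$ keeps the slacks nonnegative and at least halves the integer $g$.

After $O(\log n)$ iterations, $g=0$. The next flow then uses only pairs of slack zero, and decomposing it at the new vertices gives an optimal plan. Each iteration increases the potentials by at most a polynomial factor, so all numbers have $O(\log^2n)$ bits. Adjusting $\zeta$ absorbs the subpolynomial factors. ∎

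## References

- **[AES99]** P. K. Agarwal, A. Efrat, M. Sharir. Vertical decomposition of shallow levels in 3-dimensional arrangements and its applications. *SIAM J. Comput.*, 1999.
- **[AESW91]** P. K. Agarwal, H. Edelsbrunner, O. Schwarzkopf, E. Welzl. Euclidean minimum spanning trees and bichromatic closest pairs. *Discrete Comput. Geom.*, 1991.
- **[Ass24]** S. Assadi. A simple $(1-\varepsilon)$-approximation semi-streaming algorithm for maximum (weighted) matching. SOSA 2024.
- **[BCJW25]** L. Beretta, V. Cohen-Addad, R. Jayaram, E. Waingarten. Approximating high-dimensional Earth Mover's Distance as fast as closest pair. FOCS 2025.
- **[BCP+23]** J. van den Brand, L. Chen, R. Peng, R. Kyng, Y. P. Liu, M. Probst Gutenberg, S. Sachdeva, A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. FOCS 2023.
- **[BNW22]** A. Bernstein, D. Nanongkai, C. Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. FOCS 2022.
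- **[CCCK24]** S. Cabello, S.-W. Cheng, O. Cheong, C. Knauer. Geometric matching and bottleneck problems. SoCG 2024.
- **[Che18]** L. Chen. On the hardness of approximate and exact (bichromatic) maximum inner product. CCC 2018.
- **[CKL+22]** L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
- **[Cla95]** K. L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *J. ACM*, 1995.
- **[CSW92]** B. Chazelle, M. Sharir, E. Welzl. Quasi-optimal upper bounds for simplex range searching and new zone theorems. *Algorithmica*, 1992.
- **[CT25]** J. Chuzhoy, O. Trabelsi. Breaking the $O(mn)$-time barrier for vertex-weighted global minimum cut. STOC 2025; arXiv:2506.11926.
- **[ET75]** S. Even, R. E. Tarjan. Network flow and testing graph connectivity. *SIAM J. Comput.*, 1975.
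- **[FM95]** T. Feder, R. Motwani. Clique partitions, graph compression and speeding-up algorithms. *J. Comput. Syst. Sci.*, 1995.
- **[GRS23]** A. Gattani, S. Raghvendra, P. Shirzadian. A robust exact algorithm for the Euclidean bipartite matching problem. NeurIPS 2023.
- **[HLMT26]** G. Hoppenworth, G. Z. Li, S. Mahabadi, J. Tarnawski. Semi-streaming reachability and shortest paths in $n^{1/3+o(1)}$ passes. arXiv:2611.05061.
- **[KT19]** K. Kawarabayashi, M. Thorup. Deterministic edge connectivity in near-linear time. *J. ACM*, 2019.
- **[LS14]** Y. T. Lee, A. Sidford. Path finding methods for linear programming. FOCS 2014.
- **[LS21]** J. Li, T. Saranurak. Deterministic weighted expander decomposition in almost-linear time. arXiv:2106.01567.
- **[Mat93]** J. Matoušek. Range searching with efficient hierarchical cuttings. *Discrete Comput. Geom.*, 1993.
- **[OT03]** W. Ogryczak, A. Tamir. Minimizing the sum of the $k$ largest functions in linear time. *Inf. Process. Lett.*, 2003.
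- **[PST95]** S. Plotkin, D. Shmoys, É. Tardos. Fast approximation algorithms for fractional packing and covering problems. *Math. Oper. Res.*, 1995.
- **[Ren88]** J. Renegar. A polynomial-time algorithm, based on Newton's method, for linear programming. *Math. Program.*, 1988.
- **[Roh19]** D. Rohatgi. Conditional hardness of Earth Mover Distance. APPROX 2019.
- **[SA12]** R. Sharathkumar, P. K. Agarwal. Algorithms for the transportation problem in geometric settings. SODA 2012.
- **[Sha13]** R. Sharathkumar. A sub-quadratic algorithm for bipartite matching of planar points with bounded integer coordinates. SoCG 2013.
- **[VW18]** V. Vassilevska Williams, R. Williams. Subcubic equivalences between path, matrix, and triangle problems. *J. ACM*, 2018.
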